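\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathbf T}
\newcommand{\ldim}{\underline{\dim}}

\title{Infinite-parameter cinematic curvature\\ and absolute continuity without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Marstrand's projection theorem for arbitrary families of smooth plane curves, with no transversality assumption and no bound on the number of parameters. It implies that every non-degenerate analytic family of iterated function systems on the line, and almost every tuple in $\mathrm{SL}_2(\R)$, typically gives an absolutely continuous measure as soon as entropy exceeds contraction. We also show that every non-degenerate analytic fat solenoidal attractor has an absolutely continuous SRB measure, and that the density of states of the Anderson--Bernoulli model has an absolutely continuous component for every small coupling.
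\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Pick a function $\gamma$ on an interval at random, and consider the distribution of the number $\gamma(t)$. If
\begin{equation}\label{lines}
\gamma(t)=a_0+a_1t
\end{equation}
and the law of $(a_0,a_1)$ has dimension larger than one, then this distribution is absolutely continuous for almost every $t$, by Marstrand's theorem \cite{Mar54}. The usual proof is an $L^2$ computation, which works whenever two graphs can only meet transversally. In this form it is known as the transversality method \cite{PS95,Sol95,PS00,SSU01}. If we replace \eqref{lines} by
\begin{equation}\label{polys}
\gamma(t)=a_0+a_1t+\dots+a_dt^d,
\end{equation}
then graphs can be tangent and the computation fails. The conclusion survives. For $d=2$ see Harris \cite{Har24}. For larger $d$, the family \eqref{polys} is the model for the multi-parameter cinematic curvature condition of Chen, Guo and Yang \cite{CGY23}, and the conclusion follows from their local smoothing estimate; see also Gan, Guo and Wang \cite{GGW24} and Jeon and Oh \cite{JO26}.

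The families for which one most wants such a statement have infinitely many parameters. Two examples are
\begin{equation}\label{infinite}
\sum_{n\ge1}\omega_nt^n
\qquad\text{and}\qquad
\cfrac{1}{\omega_1-t-\cfrac{1}{\omega_2-t-\cdots}}\ ,
\end{equation}
where the $\omega_n$ are independent and take two values. The first is not transversal for $t$ near $1$, but it is an infinite convolution, and Solomyak \cite{Sol95} used this to get around the problem. The second has no such structure. We show that neither transversality, nor a convolution structure, nor a finite number of parameters is needed. \\

Here is the main result. Let $I$ be a compact interval and let $\mu$ be a finite Borel measure on $C^\infty(I)$. Write
\begin{equation}
\T^k_t\gamma:=\big(\gamma(t),\gamma'(t),\dots,\gamma^{(k)}(t)\big),
\end{equation}
and let $\mu^k_t$ be the image of $\mu$ under $\T^k_t$. Thus $\mu^0_t$ is the distribution of $\gamma(t)$. For a measure $\nu$ on a Euclidean space, let $\ldim(\nu,z):=\liminf_{r\to0}\log\nu(B(z,r))/\log r$. We define the \emph{jet dimension} by
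\begin{equation}
D(t,\gamma):=\sup_{k\ge0}\ \ldim(\mu^k_t,\T^k_t\gamma).
\end{equation}

\begin{theorem}\label{main}
Let $\mu$ be any finite Borel measure on $C^\infty(I)$. For almost every $t\in I$ the following hold.
\begin{enumerate}
\item[(i)] The restriction of $\mu$ to $\{\gamma: D(t,\gamma)>1\}$ is sent by $\gamma\mapsto\gamma(t)$ to an absolutely continuous measure.
\item[(ii)] $\ldim(\mu^0_t,\gamma(t))=\min\{1,D(t,\gamma)\}$ for $\mu$-almost every $\gamma$.
\end{enumerate}
\end{theorem}

By (ii), the threshold in (i) is sharp. The curvature condition of \cite{CGY23} asks that the $d$-jet recover all $d+1$ parameters of a curve. In Theorem \ref{main} it is enough that some jet, whose order may depend on $t$ and $\gamma$, recover more than one dimension of the family. For families with a uniform bound on the order of tangency, (ii) is essentially contained in the work of Zahl \cite{Zah26}. His estimate loses a factor $\delta^{-\epsilon}$, and so it does not give (i). \\

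Our first application is to iterated function systems. Let $\V$ be a finite set with at least two elements, and let $\Omega=\V^{\mathbb N}$. For $v\in\V$, let $f_v(t,x)$ be real analytic near $I\times[0,1]$, with $0\le f_v\le1$ and $0<|\partial_xf_v|<1$ on $I\times [0,1]$. Define
\begin{equation}
\Pi_\omega(t):=\lim_{n\to\infty}f_{\omega_1}(t,\cdot)\circ\dots\circ f_{\omega_n}(t,\cdot)(0),
\qquad K_t:=\{\Pi_\omega(t):\omega\in\Omega\}.
\end{equation}
Following Hochman \cite{Hoc14}, call the family \emph{non-degenerate} if $\Pi_\omega\not\equiv\Pi_{\omega'}$ whenever $\omega\ne\omega'$. For a probability measure $\PP$ on $\Omega$ which is invariant and ergodic under the shift $\sigma$, let $h$ be its entropy, and put
\[
\chi(t):=-\int\log|\partial_xf_{\omega_1}(t,\Pi_{\sigma\omega}(t))|\,d\PP(\omega).
\]
Let $s(t)$ be the conformal dimension, that is, the root of Bowen's pressure equation.

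\begin{theorem}\label{ifs}
Assume that the family is non-degenerate.
\begin{enumerate}
\item[(i)] For every ergodic $\PP$, the law of $\Pi_\omega(t)$ is absolutely continuous for almost every $t$ with $h>\chi(t)$.
\item[(ii)] On each compact interval where $s(t)>1$, the set of $t$ for which $K_t$ has Lebesgue measure zero has Hausdorff dimension less than one.
\end{enumerate}
\end{theorem}

The law is singular when $h<\chi(t)$, and $K_t$ is null when $s(t)<1$. Without transversality, the corresponding dimension formulas are due to Hochman \cite{Hoc14} for self-similar measures and to Rapaport \cite{Rap24} for analytic maps. Absolute continuity was obtained by Shmerkin \cite{Shm14} and Shmerkin and Solomyak \cite{SS16} for similarities with a common ratio, and by Saglietti, Shmerkin and Solomyak \cite{SSS18} for similarities whose ratios vary independently. Those proofs use convolutions. For general nonlinear systems, the results that we know of, such as \cite{SSU01}, assume transversality. \\

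Next we let $t$ be a space variable, which leads to a statement with no exceptional parameters. Let $b\ge2$ be an integer, let $1/b<\lambda<1$, and consider the map
\begin{equation}\label{skew}
(x,y)\mapsto(bx,\ \lambda y+w(x))
\end{equation}
of $(\R/\Z)\times\R$. Its attractor is the fat solenoidal attractor of Tsujii \cite{Tsu01}.

\begin{theorem}\label{solenoid}
Let $w$ be real analytic on $\R/\Z$. Then either $w(x)=u(bx)-\lambda u(x)$ for a real analytic $u$ on $\R/\Z$, so that the attractor is the graph of $u$, or the SRB measure of \eqref{skew} is absolutely continuous.
\end{theorem}

Tsujii proved absolute continuity for generic $w$, and Shen \cite{She18} treated the sine function. Ren \cite{Ren24}, building on Ren and Shen \cite{RS21}, proved the dichotomy with full dimension in place of absolute continuity. \\

We now turn to random matrix products, where uniform contraction is lost. Fix probabilities $p_v>0$ on $\V$, and let $h=-\sum p_v\log p_v$. A tuple $(B_v)\in\mathrm{SL}_2(\R)^{\V}$ is \emph{non-elementary} if the group that it generates is unbounded and preserves no nonempty finite subset of the projective line. It then has a Lyapunov exponent $\chi>0$ and a unique stationary measure on the projective line, called the Furstenberg measure. This measure is singular if $h<2\chi$; see \cite{HS17}.

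\begin{theorem}\label{furst}
For Haar almost every tuple in $\mathrm{SL}_2(\R)^{\V}$ with $h>2\chi$, the Furstenberg measure is absolutely continuous. In particular, this holds for almost every pair of matrices near the identity.
\end{theorem}

B\'ar\'any, Pollicott and Simon \cite{BPS12} obtained such a result in certain regions of positive matrices, by transversality. Explicit absolutely continuous examples were found by Bourgain \cite{Bou12} and Kittle \cite{Kit23}, and Hochman and Solomyak \cite{HS17} computed the dimension under a Diophantine condition. Symmetric tuples form a null set, and Theorem \ref{furst} says nothing about them.

The same argument covers the continued fraction in \eqref{infinite}. Let $\V\subset\R$, let $(\omega_n)_{n\in\Z}$ be independent with law $(p_v)$, and consider the operator
\begin{equation}
(H_\omega u)(n)=u(n+1)+u(n-1)+\omega_nu(n)
\end{equation}
on $\ell^2(\Z)$. Its almost sure spectrum is $\Sigma=\V+[-2,2]$. Let $L(E)$ be its Lyapunov exponent and $N(E)$ its integrated density of states.

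\begin{theorem}\label{anderson}
For almost every $E$ with $h>2L(E)$, the Furstenberg measure at energy $E$ is absolutely continuous. For almost every such $E\in\Sigma$ we have $N'(E)>0$. In particular, if $\V=\{-\lambda,\lambda\}$, then for \emph{every} sufficiently small $\lambda>0$ we have $N'>0$ almost everywhere on $\Sigma$.
\end{theorem}

For large $\lambda$ the density of states is singular \cite{CKM87,MM87}. Bourgain \cite{Bou14} proved that $N$ is differentiable away from the spectral edges for certain small algebraic $\lambda$. We are not aware of an earlier result that rules out a purely singular density of states for all small $\lambda$. Our theorem does not exclude an additional singular component. \\

Finally we record a uniform version of Theorem \ref{main}, and with it a maximal theorem for infinitely many parameters.

\begin{theorem}\label{uniform}
Given $k\ge1$ and $\alpha>1$, there are $p<\infty$ and $c>0$ such that the following hold for every compact set $\Gamma\subset C^\infty(I)$.
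\begin{enumerate}
\item[(i)] Let $\mu$ be a finite measure on $\Gamma$ with $\mu^k_t(B(z,r))\le Ar^\alpha$ for all $t,z,r$. Then $\mu^0_t$ has a density in $L^{p'}$ for all $t$ outside a set of Hausdorff dimension at most $1-c$.
\item[(ii)] Let $\pi:\Gamma\to\R^2$ satisfy $|\pi(\gamma)-\pi(\tilde\gamma)|\le A|\T^k_t\gamma-\T^k_t\tilde\gamma|^{\alpha/2}$ for all $t,\gamma,\tilde\gamma$. Then, for $f\in C_c(\R^2)$,
\[
\Big\|\sup_{\pi(\gamma)=x}\int_I|f(t,\gamma(t))|\,dt\Big\|_{L^p_x(\pi(\Gamma))}\lesssim\|f\|_{L^p(\R^2)}.
\]
\end{enumerate}
\end{theorem}

The maximal operators of \cite{CGY23} correspond to $k=d$ and $\alpha=2$, with $\Gamma$ a manifold of dimension $d+1$. For further work on finite-dimensional families see \cite{CCGSYZ26}. We make no attempt to optimize $p$.

The deep input in Theorems \ref{main} and \ref{uniform} is the local smoothing estimate of \cite{CGY23}, which rests on the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG16}. As in \cite{Zah26}, we approximate smooth curves by polynomials. At resolution $\delta$, degree $d$ suffices on intervals of length $\delta^{3/d}$. Local smoothing then yields a gain as soon as $\delta$-balls of polynomials have mass at most $\delta^{1+\epsilon}$. The point is that the exponent $1$ does not depend on $d$, whereas the cost of passing to short intervals disappears as $d\to\infty$. The functions in Theorems \ref{furst} and \ref{anderson} need not even be continuous in $t$. There we show that they still have a jet at almost every point, and that this jet determines them, through a moment problem. \\

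\noindent{\bf Notation.}
\begin{enumerate}
\item Balls are open, and $\HH$ is the upper half-plane. The space $C^\infty(I)$ has its usual topology, in which closed bounded sets are compact.
\item We write $[\omega]_n$ for the set of sequences that share their first $n$ letters with $\omega$.
\item We use two standard facts about finite measures on Euclidean spaces \cite{Fal97,Mat95}.
\begin{enumerate}
\item[(F1)] If $\nu'\le\nu$, then $\ldim(\nu',z)=\ldim(\nu,z)$ for $\nu'$-almost every $z$.
\item[(F2)] If $\nu$ vanishes on all Borel sets of Hausdorff dimension less than $s$, then $\ldim(\nu,z)\ge s$ for $\nu$-almost every $z$.
\end{enumerate}
\item Implicit constants never depend on the scales $\delta,r$ or on the indices $j,l,n$.
\end{enumerate}

\section{Iterated function systems}

In this section and the next two we take Theorems \ref{main} and \ref{uniform} for granted. Here we prove Theorem \ref{ifs}.

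Let $V$ be the complex $\epsilon$-neighbourhood of $[0,1]$ and $U$ the complex $\epsilon'$-neighbourhood of $I$, where $\epsilon'\ll\epsilon\ll1$. For $t\in U$, the maps $f_v(t,\cdot)$ are uniform contractions of $V$ into itself. Hence $\Pi_\omega$ is holomorphic and bounded on $U$, and it depends continuously on $\omega$.

The triples $(t,\omega,\omega')$ with $t\in I$ and $\omega_1\neq\omega_1'$ form a compact set. By non-degeneracy and analyticity, it is covered by the increasing open sets $\{\T^k_t\Pi_\omega\ne\T^k_t\Pi_{\omega'}\}$. So, as in \cite{Hoc14}, there is $k\geq 1$ such that
\begin{equation}\label{sep1}
|\T^k_t(\Pi_\omega-\Pi_{\omega'})|\gtrsim1\qquad\text{if }t\in I,\ \omega_1\ne\omega_1'.
\end{equation}

The difference quotient $(f_v(t,x)-f_v(t,y))/(x-y)$ does not vanish on $I\times[0,1]^2$. If $\epsilon$ is small, it equals $\pm e^{\ell_v(t,x,y)}$ with $\ell_v$ bounded and holomorphic on $U\times V^2$, and real on $I\times[0,1]^2$. Suppose that $\omega$ and $\omega'$ first differ at the letter $n+1$. Then
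\[
\Pi_{\sigma^n\omega}-\Pi_{\sigma^n\omega'}=\pm e^{-S}(\Pi_\omega-\Pi_{\omega'}),\qquad
S(t):=\sum_{l=1}^n\ell_{\omega_l}\big(t,\Pi_{\sigma^l\omega}(t),\Pi_{\sigma^l\omega'}(t)\big).
\]
By Cauchy's estimates, the first $k$ derivatives of $S$ are $O(n)$ on $I$. The last two arguments of $\ell_{\omega_l}$ differ by $O(e^{-c(n-l)})$, and therefore
\[
e^{S(t)}\simeq\Lambda_n(t,\omega):=\prod_{l=1}^n|\partial_xf_{\omega_l}(t,\Pi_{\sigma^l\omega}(t))|,\qquad t\in I.
\]
Leibniz's rule and \eqref{sep1} now give
\[
|\T^k_t(\Pi_\omega-\Pi_{\omega'})|\ge r_n:=c\,(n+1)^{-k}\Lambda_n(t,\omega).
\]
The sequence $r_n$ decreases, and $r_{n+1}\simeq r_n$. If $\mu$ is the law of $\Pi_\omega$ under $\PP$, it follows that
\begin{equation}\label{cyl}
\mu^k_t\big(B(\T^k_t\Pi_\omega,r_n)\big)\le\PP([\omega]_n).
\end{equation}
By the theorems of Birkhoff and Shannon--McMillan--Breiman, $D(t,\Pi_\omega)\ge h/\chi(t)$ for every $t$ and almost every $\omega$. Theorem \ref{main}(i) gives part (i).

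For part (ii), let $1<\alpha<s(t_0)$. Take for $\PP$ the Gibbs measure at $t_0$, for which $\PP([\omega]_n)\simeq\Lambda_n(t_0,\omega)^{s(t_0)}$ for all $\omega$. We have $\Lambda_n(t,\omega)\ge e^{-Cn|t-t_0|}\Lambda_n(t_0,\omega)$ and $\Lambda_n\le e^{-cn}$. Hence $\PP([\omega]_n)\lesssim r_n^\alpha$ for all $t$ near $t_0$. By \eqref{cyl}, Theorem \ref{uniform}(i) applies on an interval around $t_0$. Finitely many such intervals cover the given one, and $\mu^0_t$ is supported on $K_t$. This proves (ii).

\section{Proof of Theorem \ref{solenoid}}

Let $\V=\{0,\dots,b-1\}$, with the uniform product measure $\PP$ on $\Omega$. Put
\[
a_n(\omega):=\omega_1+\omega_2b+\dots+\omega_nb^{n-1},\qquad x_n:=\frac{x+a_n(\omega)}{b^n},\qquad
S_\omega(x):=\sum_{n\ge1}\lambda^{n-1}w(x_n).
\]
The SRB measure is the law of $(x,S_\omega(x))$ under $dx\times\PP$ on $[0,1]\times\Omega$; see \cite{Tsu01}. The functions $S_\omega$ are holomorphic and bounded in a strip around $\R$, and they depend continuously on $\omega$. The next claim is known (see \cite{RS21,Ren24}), and we include a short proof.

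\begin{claim}\label{dich}
Either $w(x)=u(bx)-\lambda u(x)$ with $u$ analytic and periodic, or $S_\omega\not\equiv S_{\omega'}$ whenever $\omega_1\ne\omega_1'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{dich}]
Extend the Fourier coefficients $\widehat w$ by zero outside $\Z$. Then
\[
S_\omega(x)=\sum_{\xi\in\Z[1/b]}c(\xi)\,e^{2\pi i\xi a_n(\omega)}\,e^{2\pi i\xi x},\qquad
c(\xi):=\sum_{l\ge1}\lambda^{l-1}\widehat w(b^l\xi),
\]
where in each term $n$ is any integer with $b^n\xi\in\Z$. The series converges absolutely. If $c$ is supported on $\Z$, then $S_\omega$ is a periodic function $u$ independent of $\omega$. The identity $S_\omega(x)=w(x_1)+\lambda S_{\sigma\omega}(x_1)$ then gives the first alternative.

Otherwise $c(a/b^j)\ne0$ for some integer $a$ with $a/b^j\notin\Z$. Since $c(\xi/b)=\widehat w(\xi)+\lambda c(\xi)$, we get $c(a/b^n)\ne0$ for all $n\ge j$. Suppose that $S_\omega\equiv S_{\omega'}$. Comparing the coefficients of these almost periodic functions, we see that $b^n$ divides $a\,(a_n(\omega)-a_n(\omega'))$ for all $n\geq j$. For large $n$ this forces $b$ to divide $a_n(\omega)-a_n(\omega')$, that is, $\omega_1=\omega_1'$.
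\end{proof}

Assume the second alternative. The compactness argument behind \eqref{sep1} gives $k\ge1$ and $0<c<1$ with $|\T^k_x(S_\omega-S_{\omega'})|\ge c$ for $x\in[0,1]$ and $\omega_1\ne\omega_1'$. If $\omega'\in[\omega]_n$, then
\[
(S_\omega-S_{\omega'})(x)=\lambda^n(S_{\sigma^n\omega}-S_{\sigma^n\omega'})(x_n).
\]
So two sequences that first differ at the letter $n+1$ have $k$-jets at distance at least $r_n:=c(\lambda b^{-k})^n$. With $\mu$ the law of $S_\omega$, we obtain
\begin{equation}\label{solball}
\mu^k_x\big(B(\T^k_xS_\omega,r_n)\big)\le b^{-n}\mu^0_{x_n}\big(B(S_{\sigma^n\omega}(x_n),b^{-kn})\big).
\end{equation}

Let $d_*\le1$ be the essential infimum of $\ldim(\mu^0_x,S_\omega(x))$ over $(x,\omega)$, and let $\eta>0$. For large $A$, the set $Z$ of pairs $(x,\omega)$ with $\mu^0_x(B(S_\omega(x),r))\le Ar^{d_*-\eta}$ for all $r\le1$ has positive measure. The map $(x,\omega)\mapsto(x_1,\sigma\omega)$ is a two-sided Bernoulli shift. Almost every orbit therefore visits $Z$ at times $n_1<n_2<\cdots$ with $n_{i+1}/n_i\to1$. We use \eqref{solball} at these times and let $\eta\to0$. This gives, almost everywhere,
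\[
D(x,S_\omega)\ge D_*:=\frac{\log b+d_*\,k\log b}{\log(1/\lambda)+k\log b}.
\]
The number $D_*$ lies strictly between $d_*$ and $\log b/\log(1/\lambda)>1$. Theorem \ref{main}(ii) says that $d_*\ge\min\{1,D_*\}$. Hence $d_*=1$ and $D_*>1$. By Theorem \ref{main}(i), $\mu^0_x$ is absolutely continuous for almost every $x$, and so is the SRB measure.

\section{Random matrix products}

\subsection{Monotone families}

Let $\PP$ be the product measure on $\Omega$ given by $(p_v)$. For $v\in\V$, let $A_v(t)$ be a $2\times2$ matrix whose entries are real affine functions of $t$, with $\det A_v(t)>0$ for $t\in\R$. Matrices act by M\"obius transformations. Put
\[
M_n(t,\omega):=A_{\omega_1}(t)\cdots A_{\omega_n}(t),\qquad
\widetilde M_n:=\frac{M_n}{\sqrt{\det M_n}},\qquad m_n(t,\omega):=M_n(t,\omega)\cdot0 .
\]
We make two assumptions.
\begin{enumerate}
\item[(M1)] For $n\ge1$, $m_n(\cdot,\omega)$ is a rational function that maps $\HH$ into $\HH$.
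\item[(M2)] If $m_n(\cdot,\omega)$ and $m_n(\cdot,\omega')$ converge on $\HH$ to the same function, then $\omega_1=\omega_1'$.
\end{enumerate}
Passing to complex values of a monotone parameter is a familiar device from the work of Herman and Kotani on Lyapunov exponents. Let $T$ be the set of real $t$ at which the matrices $A_v/\sqrt{\det A_v}$ form a non-elementary tuple. For $t\in T$, let $\chi(t)$ be the Lyapunov exponent and $\nu_t$ the Furstenberg measure.

\begin{proposition}\label{mono}
Under (M1) and (M2), $\nu_t$ is absolutely continuous for almost every $t\in T$ with $h>2\chi(t)$.
\end{proposition}

We use the law of large numbers for matrix coefficients \cite[Part A, Chapter VI]{BL85}: for each $t\in T$, almost surely, every entry of $\widetilde M_n(t,\omega)$ has modulus $e^{(\chi(t)+o(1))n}$.

We also need an elementary remark. Let $F\not\equiv0$ be a rational function with at most $n$ zeros and poles in $\mathbb C$, counted with multiplicity, and let $\rho(t)$ be the distance from $t$ to them. Then
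\begin{equation}\label{rat}
|\{t\in\R:\rho(t)<r\}|\le2nr,\qquad
|F(z)|\le e^{2\theta n}|F(t)|\quad\text{if }|z-t|\le\theta\rho(t),\ \theta\le\tfrac12.
\end{equation}
The second bound follows by factoring $F$.

Let $g_n:=m_n-m_{n-1}$, where $m_0=0$. For $R\in\mathbb N$, let $G_R$ be the set of $(t,\omega)\in[-R,R]\times\Omega$ such that, for every $n\ge1$,
\begin{equation}\label{GR}
g_n(\cdot,\omega)\text{ is holomorphic and bounded by }Re^{-n/R}\text{ on the disc }|z-t|<n^{-4}/R.
\end{equation}
This set is compact. On it, Cauchy's estimates show that the Taylor series of $m_n(t+z,\omega)$ converges coefficient by coefficient to a formal power series
\[
\widehat m(t,\omega)=\sum_{l\ge0}c_l(t,\omega)z^l .
\]

\begin{claim}\label{smooth}
Almost every $(t,\omega)\in T\times\Omega$ lies in some $G_R$, and each fixed derivative of $\widetilde M_n(\cdot,\omega)$ at $t$ has size at most $e^{(\chi(t)+o(1))n}$. For each $R$ there is a Borel map $\omega\mapsto\gamma_\omega\in C^\infty([-R,R])$ such that $\widehat m(t,\omega)$ is the Taylor series of $\gamma_\omega$ at $t$ whenever $(t,\omega)\in G_R$.
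\end{claim}

\begin{proof}[Proof of Claim \ref{smooth}]
Let $d_n$ be the lower right entry of $M_n$, and $b_v$ the upper right entry of $A_v$. Then $g_n=b_{\omega_n}\det M_{n-1}/(d_nd_{n-1})$. So for $t\in T$ we have $|g_n(t,\omega)|\le e^{-(2\chi(t)+o(1))n}$ almost surely.

Fix $\omega$, and consider those of $g_n$, $1/\det M_n$ and the entries of $M_n$ that do not vanish identically. They have $O(n)$ zeros and poles. By \eqref{rat} and the Borel--Cantelli lemma, almost every $t$ is at distance at least $c(t)n^{-3}$ from these points, for all $n$. By \eqref{rat} again, on the disc of radius $c(t)n^{-4}/2$ about $t$ each of these functions is bounded by a constant times its modulus at $t$. This gives \eqref{GR} for large $R$. With Cauchy's estimates it also gives the bound for the derivatives of $\widetilde M_n$.

Let $\zeta_n(\cdot,\omega)$ be the indicator function of the $n^{-4}/(2R)$-neighbourhood of $\{t:(t,\omega)\in G_R\}$, convolved with a bump function of integral one and radius $n^{-4}/(8R)$. By \eqref{GR}, the series $\gamma_\omega:=\sum_n\zeta_ng_n$ converges in $C^\infty$. It has the required Taylor series, since each $\zeta_n$ equals $1$ near the points in question.
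\end{proof}

The series $\widehat m$ may diverge. The next claim shows that it nevertheless remembers the first letter.

\begin{claim}\label{moment}
For almost every $(t,\omega)\in G_R$ there is a finite positive measure $\tau$ on $\R$, determined by $\widehat m(t,\omega)$ alone, such that $\tau(\R)=c_1$ and
\begin{equation}\label{herg}
\lim_{n\to\infty}m_n(t+z,\omega)=c_0+\int\frac{z}{1-zy}\,d\tau(y),\qquad z\in\HH.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{moment}]
Fix $\omega$. Let $\Delta_0:=m_1$ and $\Delta_j:=m_{2^j}-m_{2^{j-1}}$ for $j\geq1$, and omit those $\Delta_j$ that are constant. Each $\Delta_j$ has $O(2^j)$ zeros and poles. Let $\rho_j(t)$ be the distance to them. By \eqref{rat},
\[
\int_{-R}^R\rho_j(t)^{-1/2}\,dt\lesssim2^{j/2}.
\]
If $(t,\omega)\in G_R$, then $|\Delta_j(t)|\lesssim e^{-2a2^j}$ for some $a=a(R)>0$. By \eqref{rat} with a small fixed $\theta$, we have $|\Delta_j|\lesssim e^{-a2^j}$ on the disc of radius $\theta\rho_j(t)$ about $t$. Cauchy's estimates give, for $l\ge1$,
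\[
|c_l|\lesssim\sum_je^{-a2^j}(\theta\rho_j)^{-l},\qquad\text{and hence}\qquad
|c_l|^{\frac1{2l}}\lesssim\sum_je^{-a2^j/(2l)}\rho_j^{-1/2}.
\]
The integral in $t$ of the last sum is $O(l^{1/2})$. By Fatou's lemma along odd integers, for almost every $t$ with $(t,\omega)\in G_R$,
\begin{equation}\label{riesz}
\liminf_{l\to\infty}\ l^{-1}|c_{2l+1}|^{\frac1{2l}}<\infty .
\end{equation}

By (M1), $m_n$ is the sum of a non-decreasing real affine function and finitely many terms $\beta/(x-\cdot)$ with $\beta>0$ and $x\in\R$. Therefore
\[
m_n(t+z,\omega)=m_n(t,\omega)+\int\frac z{1-zy}\,d\tau_n(y)
\]
for a finitely supported positive measure $\tau_n$. Its $l$-th moment is the coefficient of $z^{l+1}$, and so it converges to $c_{l+1}$. Thus the $\tau_n$ are tight, and each weak limit $\tau$ has the moments $c_1,c_2,\dots$. The claim is clear if $c_1=0$. Otherwise $(c_{2l+1}/c_1)^{1/(2l)}$ is non-decreasing by H\"older's inequality, so \eqref{riesz} implies that $\sum_lc_{2l+1}^{-1/(2l)}=\infty$. By Carleman's theorem \cite{Akh65}, only one measure has these moments. Hence $\tau_n\to\tau$ weakly. This gives \eqref{herg}, because the integrand is bounded and continuous in $y$.
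\end{proof}

Let $X_k(t,\omega):=(c_0,\dots,c_k)$. The last step is a counting argument, related to the projection entropy of Feng and Hu \cite{FH09}.

\begin{claim}\label{count}
For almost every $t\in T$ with $h>2\chi(t)$, there are $k$, $\alpha>1$ and sets $\Omega_C$, $C\in\mathbb N$, whose union has full measure, such that
\[
\PP\{\omega\in\Omega_C:X_k(t,\omega)\in B(z,r)\}\lesssim_{t,C} r^\alpha\qquad\text{for all }z,r.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{count}]
Fix $t$ such that Claims \ref{smooth} and \ref{moment} hold for almost every $\omega$. We consider only those $\omega$ for which they hold at every shift $\sigma^i\omega$. For these sequences, $\widehat m(\omega)$ determines $\omega_1$, by \eqref{herg} and (M2).

Let $\eta>0$ be small. By Lusin's theorem there is a compact set $\Omega'$ of such sequences, with $\PP(\Omega')>1-\eta$, on which all the $c_l$ are continuous. As in \eqref{sep1}, there is $k$ such that
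\begin{equation}\label{sep2}
|X_k(\omega)-X_k(\omega')|\gtrsim1\qquad\text{if }\omega,\omega'\in\Omega',\ \omega_1\ne\omega_1'.
\end{equation}
Call $i\ge0$ a bad time for $\omega$ if $\sigma^i\omega\notin\Omega'$. Let $\Omega_C$ be the set of $\omega$ such that, for all $n\ge0$:
\begin{enumerate}
\item[(a)] there are at most $\eta n+C$ bad times $i<n$;
\item[(b)] $\PP([\omega]_n)\le Ce^{-(h-\eta)n}$;
\item[(c)] $\widetilde M_n$ and its first $k$ derivatives at $t$ are bounded by $Ce^{(\chi+\eta)n}$.
\end{enumerate}
By the ergodic theorem and Claim \ref{smooth}, the union of these sets has full measure.

Suppose that $\omega,\omega'\in\Omega_C$ first differ at the letter $i+1$, and that $i$ is bad for neither. Let $(P,Q)$ be the Taylor series of the second row of $\widetilde M_i$. Since $m_{n+i}(\omega)=\widetilde M_i\cdot m_n(\sigma^i\omega)$, letting $n\to\infty$ gives the identity of formal series
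\[
\widehat m(\sigma^i\omega)-\widehat m(\sigma^i\omega')
=\big(\widehat m(\omega)-\widehat m(\omega')\big)\big(P\,\widehat m(\sigma^i\omega)+Q\big)\big(P\,\widehat m(\sigma^i\omega')+Q\big).
\]
The function $X_k$ is bounded on $\Omega'$. So (c) and \eqref{sep2} give
\begin{equation}\label{sep3}
|X_k(\omega)-X_k(\omega')|\gtrsim e^{-2(\chi+\eta)i}.
\end{equation}

Now consider the $\omega\in\Omega_C$ for which $X_k(\omega)$ lies in a given ball of radius $ce^{-2(\chi+\eta)n}$, where $c$ is small. For each of them, record the bad times $i<n$ and the letters $\omega_{i+1}$ at those times. By \eqref{sep3}, two sequences with the same record share their first $n$ letters. By (a), there are $O(e^{\epsilon(\eta)n})$ records, where $\epsilon(\eta)\to0$ as $\eta\to0$. By (b), the set under consideration has measure $O(e^{-(h-\eta-\epsilon(\eta))n})$. The claim follows with
\[
\alpha=\frac{h-\eta-\epsilon(\eta)}{2(\chi+\eta)},
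\]
which exceeds $1$ if $\eta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
Fix $R$, and let $\mu$ be the law of the function $\gamma_\omega$ from Claim \ref{smooth}. On $G_R$, the vectors $X_k(t,\omega)$ and $\T^k_t\gamma_\omega$ differ only by factorials. By Claim \ref{count} and (F1), $D(t,\gamma_\omega)>1$ for almost every $(t,\omega)\in G_R$ with $t\in T$ and $h>2\chi(t)$. By Theorem \ref{main}(i), for almost every such $t$ the restriction of $\PP$ to $\{\omega:(t,\omega)\in G_R\}$ has an absolutely continuous image under $c_0(t,\cdot)$. Let $R\to\infty$. The law of $c_0(t,\omega)=\lim m_n(t,\omega)$ is stationary, so it equals $\nu_t$.
\end{proof}

\subsection{Proof of Theorem \ref{furst}}

Given a tuple $(B_v)$, put
\[
A_v(t):=B_v\begin{pmatrix}1&t\\-t&1\end{pmatrix}=\sqrt{1+t^2}\,B_vR_\theta,
\]
where $R_\theta$ is a rotation and $t=\tan\theta$. The Cayley transform $\mathcal C(x)=(1+ix)/(1-ix)$ maps $\HH$ onto the unit disc, and
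\[
\mathcal C\Big(\frac{x+t}{1-tx}\Big)=\mathcal C(x)\,\mathcal C(t).
\]
This gives (M1) by induction. It also gives $m_n(i,\omega)=B_{\omega_1}\cdot i$. So (M2) holds if the points $B_v\cdot i$ are distinct, which is true for almost every tuple.

Almost every tuple is non-elementary. Let $Z$ be the Borel set of non-elementary tuples with $h>2\chi$ whose Furstenberg measure is not absolutely continuous. By Proposition \ref{mono}, for almost every $(B_v)$ the set of $\theta$ with $(B_vR_\theta)\in Z$ is null. Fubini's theorem and the invariance of Haar measure show that $Z$ is null. The last assertion of the theorem holds because $\chi\le\max_v\log\|B_v\|$.

\subsection{Proof of Theorem \ref{anderson}}

Take
\[
A_v(t):=\begin{pmatrix}0&1\\-1&v-t\end{pmatrix},\qquad\text{so that}\qquad
m_n(t,\omega)=\frac1{\omega_1-t-m_{n-1}(t,\sigma\omega)}.
\]
Induction gives (M1) and the bound $|m_n|\le1/\operatorname{Im}t$. Hence $|1/m_n+t-\omega_1|\le1/\operatorname{Im}t$, which implies (M2).

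The following facts are standard; see \cite[Part B]{BL85}. We have $T=\R$ and $\chi=L$. The limit $m(z,\omega)$ of $m_n(z,\omega)$ on $\HH$ is the half-line Green function, and
\begin{equation}\label{green}
\int\frac{dN(x)}{x-z}=\mathbb E\,\frac1{\omega_0-z-m(z,\omega^+)-m(z,\omega^-)},\qquad
\omega^\pm:=(\omega_{\pm1},\omega_{\pm2},\dots).
\end{equation}
Proposition \ref{mono} thus gives the first assertion: for almost every $E$ with $h>2L(E)$, the measure $\nu_E$ has a density $\varrho$.

Suppose in addition that $E\in\Sigma$. Apart from countably many $E$, some $A_v(E)$ is conjugate to an irrational rotation. By stationarity it maps $\{\varrho>0\}$ into itself, up to a null set. By ergodicity, $\varrho>0$ almost everywhere.

Consider the density of the law of $c_0(E,\omega)$ on the event $c_1(E,\omega)\le R$, and let $\varrho_R$ be its minimum with $R$. The functions $\varrho_R*\varrho_R$ are continuous, and they increase to $\varrho*\varrho$, which is positive everywhere. Fix $v\in\V$, and take $R$ with $\varrho_R*\varrho_R(v-E)>0$. By independence, the event
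\[
c_1(E,\omega^\pm)\le R,\qquad|\omega_0-E-c_0(E,\omega^+)-c_0(E,\omega^-)|\le\epsilon
\]
has probability $\gtrsim\epsilon$ for small $\epsilon$.

By \eqref{herg}, $|m(E+i\epsilon,\omega)-c_0|\le c_1\epsilon$. Take $z=E+i\epsilon$ in \eqref{green}. The denominator always has imaginary part at most $-\epsilon$, and on the above event it has modulus at most $(2R+2)\epsilon$. So the imaginary part of \eqref{green} stays bounded away from zero as $\epsilon\to0$. By Fatou's theorem it tends to $\pi N'(E)$ for almost every $E$. This proves the second assertion.

Finally let $\V=\{-\lambda,\lambda\}$. As an infimum of continuous functions, $L$ is upper semicontinuous in $(\lambda,E)$. It vanishes on $\{0\}\times[-2,2]$. Hence $2L<h$ on all of $\Sigma$ when $\lambda$ is small.

\section{Reduction to a single scale}

From now on $I=[0,1]$. Fix an even Schwartz function $\varphi\ge0$ with integral one and compactly supported Fourier transform. Put
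\[
\varphi_\delta(y):=\delta^{-1}\varphi(y/\delta),\qquad\psi_\delta:=\varphi_\delta-\varphi_{2\delta},\qquad
f_\delta(t,\cdot):=f(t,\cdot)*\psi_\delta .
\]
Given a compact set $\Gamma\subset C^\infty(I)$, an integer $k\ge1$ and $\alpha,A>0$, define
\begin{equation}\label{G}
G:=\big\{(t,\gamma)\in I\times\Gamma:\ \mu^k_t(B(\T^k_t\gamma,r))\le Ar^\alpha\text{ for all }r>0\big\}.
\end{equation}
By Fatou's lemma, $G$ is compact. For a closed interval $J\subset I$, let $\Gamma_J$ be the set of $\gamma$ such that $(t,\gamma)\in G$ for some $t\in J$. We write $\Gamma_t$ when $J=\{t\}$.

\begin{proposition}\label{scale}
Let $k\geq1$ and $\alpha>1$. There are $p\in(1,\infty)$ and $\beta,\kappa\in(0,1)$, depending only on $k$ and $\alpha$, such that
\begin{equation}\label{scaleest}
\Big\|\int_Jf_\delta(t,\gamma(t))\,dt\Big\|_{L^p(\Gamma_J,\mu)}\lesssim\delta^\kappa|J|^{1-\frac1p}\|f\|_{L^p(J\times\R)}
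\end{equation}
whenever $0<\delta<1$ and $\delta^\beta\le|J|\le2\delta^\beta$. The constant depends only on $k,\alpha,A,\Gamma$ and the mass of $\mu$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}(i), given Proposition \ref{scale}]
The measure $\mu$ is carried by countably many compact sets. So, up to a null set, $\{D>1\}$ is covered by countably many sets \eqref{G} with $\alpha>1$. Fix one of them. Let $\nu_t$ be the image of $\mu|_{\Gamma_t}$ under $\gamma\mapsto\gamma(t)$. It suffices to show that $\nu_t$ is absolutely continuous for almost every $t$.

Let $J_j(t)$ be the dyadic interval of length $2^{-\lfloor\beta j\rfloor}$ that contains $t$. Let $\nu_{t,j}$ be the image of $\mu|_{\Gamma_{J_j(t)}}$ under $\gamma\mapsto\gamma(t)$. Then $\nu_t\le\nu_{t,j}\le\nu_{t,j-1}$. Put $q=p'$. By \eqref{scaleest}, H\"older's inequality and duality,
\[
\int_J\|\nu_{t,j}*\psi_{2^{-j}}\|_q^q\,dt\lesssim2^{-j\kappa q}|J|
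\]
for each interval $J$ of the $j$-th partition. Summing over $J$, we get
\begin{equation}\label{decay}
\int_I\|\nu_{t,j}*\psi_{2^{-j}}\|_q^q\,dt\lesssim2^{-j\kappa q}.
\end{equation}
Since $\varphi\ge0$,
\[
\nu_{t,j}*\varphi_{2^{-j}}\le\nu_{t,j-1}*\varphi_{2^{-j+1}}+|\nu_{t,j}*\psi_{2^{-j}}|.
\]
Iterating this inequality gives
\[
\sup_{j\geq 0}\ \nu_t*\varphi_{2^{-j}}\le\nu_{t,0}*\varphi+\sum_{j\ge1}|\nu_{t,j}*\psi_{2^{-j}}|.
\]
By \eqref{decay}, the right hand side belongs to $L^q(I\times\R)$. Hence $\nu_t$ has a density in $L^q$ for almost every $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
The inequality $\le$ is clear. For the converse we use the standard device of adding an independent Cantor set. Fix a set \eqref{G} with $\alpha=s<1$, and define $\nu_t$ as above. By (F1) and (F2), it suffices to prove the following for each $u\in(1-s,1)$: for almost every $t$, the measure $\nu_t$ vanishes on all sets of Hausdorff dimension less than $1-u$.

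Let $\vartheta$ be an Ahlfors regular measure of dimension $u$, with support $K\subset[0,1]$. Let $P$ be uniformly distributed in the unit ball of the space of polynomials of degree at most $k$. Then $\T^k_tP$ is bounded and has a bounded density on $\R^{k+1}$. Fix $(t,\gamma)\in G$ and $a\in K$, and consider
\[
(\mu\times\vartheta)\big\{(\tilde\gamma,\tilde a):|\T^k_t(\tilde\gamma-\gamma)+(\tilde a-a)\T^k_tP|<r\big\}.
\]
If $r+|\tilde a-a|\simeq\rho$, then the condition forces $|\T^k_t(\tilde\gamma-\gamma)|\lesssim\rho$, and it holds with probability $O((r/\rho)^2)$. Summing over dyadic $\rho\ge r$, we see that the above quantity has expectation
\[
\lesssim\sum_\rho\rho^{s+u}(r/\rho)^2\lesssim r^{s+u}.
\]
By the Borel--Cantelli lemma and Fubini's theorem, there is a $P$ such that the law of $\gamma+aP$ has jet dimension at least $s+u>1$ at $(t,\gamma+aP)$, for almost all $(t,\gamma)\in G$ and $a\in K$.

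By part (i), for almost every $t$ the image of $\nu_t\times\vartheta$ under $(y,a)\mapsto y+aP(t)$ is absolutely continuous. If $\dim_HZ<1-u$, then $\dim_H(Z\times K)<1$, so $Z+P(t)K$ is Lebesgue null. Therefore $\nu_t(Z)=0$.
\end{proof}

\section{Proof of Proposition \ref{scale}}

We first state the estimate that we take from \cite{CGY23}. Let $d\ge3$, and for $\mathbf v\in\R^{d-1}$ put
\[
\gamma_0(\theta;\mathbf v):=\sum_{i=1}^{d-2}v_i\frac{\theta^i}{i!}+(1+v_{d-1})\frac{\theta^d}{d!},\qquad
\mathcal Af(x,y;\mathbf v):=\int f(x-\theta,y-\gamma_0(\theta;\mathbf v))\,\zeta(\theta;\mathbf v)\,d\theta.
\]
Here $\zeta$ is a smooth function with sufficiently small support that equals $1$ near the origin. The function $\gamma_0$ is one of the normal forms of \cite{CGY23}. By \cite[Proposition 5.2]{CGY23}, there is $p=p(d)>d$ such that
\begin{equation}\label{ls}
\|\mathcal AP_jf\|_{L^p(\R^2\times\R^{d-1})}\lesssim_\epsilon2^{-\frac{(d-\epsilon)j}p}\|f\|_{L^p(\R^2)}
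\end{equation}
for all $\epsilon>0$ and $j\ge1$, where $P_j$ is a Littlewood--Paley projection to frequencies of size $2^j$. The same bound is trivial for the low frequency part $P_0$.

Let $\mathcal P_d\simeq\R^{d+1}$ be the space of polynomials of degree at most $d$.

\begin{lemma}\label{model}
For every unit ball $B\subset\mathcal P_d$ and every $0<\epsilon<1$,
\[
\int_B\Big|\int_0^1f_\delta(s,Q(s))\,ds\Big|^pdQ\lesssim_{d,\epsilon}\delta^{d-\epsilon}\|f\|_{L^p([0,1]\times\R)}^p .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{model}]
The function $\psi_1$ is the derivative of a Schwartz function. Hence $\|P_jf_\delta\|_p\lesssim\min\{1,2^j\delta\}\|f\|_p$. Summing \eqref{ls} over $j$ and using $p>d$, we get
\[
\|\mathcal Af_\delta\|_p^p\lesssim\delta^{d-\epsilon}\|f\|_p^p.
\]
Suppose that $f$ is supported in $[0,c]\times\R$ with $c$ small. Then so is $f_\delta$, and for $(x,y,\mathbf v)$ near the origin,
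\[
\mathcal Af_\delta(x,y;\mathbf v)=\int_0^cf_\delta(s,Q(s))\,ds,\qquad Q(s):=y-\gamma_0(x-s;\mathbf v).
\]
At the origin, the derivatives of $Q$ with respect to $y,v_1,\dots,v_{d-2},x,v_{d-1}$ are nonzero multiples of $1,s,\dots,s^d$. So $(x,y,\mathbf v)\mapsto Q$ is a local diffeomorphism. After rescaling $s$, this proves the lemma with $B$ replaced by one fixed small ball. The shears $(s,y)\mapsto(s,y+Q_0(s))$ preserve $L^p$ norms and commute with $f\mapsto f_\delta$. The same bound therefore holds on every translate of that ball, and boundedly many translates cover $B$.
\end{proof}

We now prove the proposition. Choose $d$ so large that
\[
\beta:=3/d\qquad\text{satisfies}\qquad\alpha':=\alpha(1-k\beta)>1,
\]
and let $p=p(d)$. Write $J=[t_0,t_0+\ell]$ and $g(s,y):=f(t_0+\ell s,y)$ for $0\le s\le1$. Then \eqref{scaleest} reads
\begin{equation}\label{goal}
\Big\|\int_0^1g_\delta(s,\gamma(t_0+\ell s))\,ds\Big\|_{L^p(\Gamma_J,\mu)}\lesssim\delta^\kappa\|g\|_p .
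\end{equation}
Let $Q_\gamma\in\mathcal P_d$ be the Taylor polynomial of $s\mapsto\gamma(t_0+\ell s)$ at $s=0$. These polynomials lie in a bounded set. The remainder and its first $k$ derivatives are $O(\ell^{d+1})=O(\delta^3)$ on $[0,1]$. Since $|\partial_yg_\delta(s,y)|\lesssim\delta^{-2}\|g(s,\cdot)\|_p$, replacing $\gamma(t_0+\ell s)$ by $Q_\gamma(s)$ changes the integral in \eqref{goal} by $O(\delta\|g\|_p)$. So it remains to bound $\|F\|_{L^p(\tilde\mu)}$, where
\[
F(Q):=\int_0^1g_\delta(s,Q(s))\,ds
\]
and $\tilde\mu$ is the image of $\mu|_{\Gamma_J}$ under $\gamma\mapsto Q_\gamma$.

\begin{claim}\label{ball}
Every ball of radius $\delta$ in $\mathcal P_d$ has $\tilde\mu$-measure $O(\delta^{\alpha'})$.
\end{claim}

\begin{proof}[Proof of Claim \ref{ball}]
We may assume that the ball contains $Q_\gamma$ for some $\gamma\in\Gamma_J$. Pick $t\in J$ with $(t,\gamma)\in G$. If $\tilde\gamma\in\Gamma_J$ and $Q_{\tilde\gamma}$ lies in the same ball, then
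\[
\ell^i|\tilde\gamma^{(i)}(t)-\gamma^{(i)}(t)|\lesssim\delta,\qquad0\le i\le k.
\]
Thus $|\T^k_t\tilde\gamma-\T^k_t\gamma|\lesssim\delta^{1-k\beta}$, and the claim follows from \eqref{G}.
\end{proof}

The function $F$ is bounded, and its Fourier transform is supported in a ball of radius $O(1/\delta)$ about the origin. Hence $|F|^p\lesssim|F|^p*W_\delta$, where $W_\delta(Q):=\delta^{-d-1}(1+|Q|/\delta)^{-2d-4}$. The measure $\tilde\mu$ has bounded support, so Claim \ref{ball} gives
\[
\tilde\mu*W_\delta(Q)\lesssim\delta^{\alpha'-d-1}(1+|Q|)^{-d-2}.
\]
We cover $\mathcal P_d$ by unit balls and apply Lemma \ref{model} on each of them, obtaining
\[
\int|F|^p\,d\tilde\mu\lesssim\int|F|^p\,(\tilde\mu*W_\delta)\,dQ\lesssim\delta^{\alpha'-d-1}\,\delta^{d-\epsilon}\|g\|_p^p=\delta^{\alpha'-1-\epsilon}\|g\|_p^p .
\]
For small $\epsilon$ the exponent is positive. This proves \eqref{goal}, and with it Proposition \ref{scale}.

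\section{Maximal operators with infinitely many parameters}

It remains to prove Theorem \ref{uniform}. Under the hypothesis of part (i), the set \eqref{G} is all of $I\times\Gamma$. So $\Gamma_J=\Gamma$ and $\nu_{t,j}=\mu^0_t$.

Put $\Phi_j(t):=\|\mu^0_t*\psi_{2^{-j}}\|_{p'}$. This function is Lipschitz with constant $O(2^{2j})$, because the derivatives $\gamma'$ are uniformly bounded. If $j$ is large and $\Phi_j(t)>2^{-j\kappa/2}$, then $\Phi_j\gtrsim2^{-j\kappa/2}$ on the dyadic interval of length $2^{-3j}$ containing $t$. By \eqref{decay} and Chebyshev's inequality, there are $O(2^{3j-j\kappa/2})$ such intervals. The set of $t$ for which this happens for infinitely many $j$ therefore has Hausdorff dimension at most $1-\kappa/6$. For all other $t$, the series
\[
\mu^0_t=\mu^0_t*\varphi+\sum_{j\ge1}\mu^0_t*\psi_{2^{-j}}
\]
converges in $L^{p'}$. This proves (i).

Under the same hypothesis, we may sum \eqref{scaleest} over the intervals $J$ by H\"older's inequality, and then over $\delta=2^{-j}$. The term $f(t,\cdot)*\varphi$ is bounded pointwise by a constant times $\|f(t,\cdot)\|_p$. We obtain
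\begin{equation}\label{avg}
\Big\|\int_If(t,\gamma(t))\,dt\Big\|_{L^p(\mu)}\lesssim\|f\|_{L^p(\R^2)},\qquad f\in C_c(\R^2).
\end{equation}

Now let $\pi$ be as in (ii), and let $f\in C_c(\R^2)$. Since $\Gamma$ is compact and $\pi$ is continuous, there is a Borel map $x\mapsto\gamma_x\in\pi^{-1}(x)$ that attains the supremum. Let $\mu$ be the image of Lebesgue measure on $\pi(\Gamma)$ under this map. The points $x$ with $\T^k_t\gamma_x\in B(z,r)$ form a set of diameter $O(r^{\alpha/2})$. Hence $\mu^k_t(B(z,r))\lesssim r^\alpha$, with a constant independent of $f$. Applying \eqref{avg} to $|f|$ proves (ii).

\begin{thebibliography}{CCGSYZ26}

\bibitem[Akh65]{Akh65} N. I. Akhiezer, \emph{The classical moment problem}, Oliver and Boyd, 1965.

\bibitem[BPS12]{BPS12} B. B\'ar\'any, M. Pollicott and K. Simon, Stationary measures for projective transformations: the Blackwell and Furstenberg measures, \emph{J. Stat. Phys.} 148 (2012).

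\bibitem[BL85]{BL85} P. Bougerol and J. Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem[Bou12]{Bou12} J. Bourgain, Finitely supported measures on $SL_2(\R)$ which are absolutely continuous at infinity, in \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2050, 2012.

\bibitem[Bou14]{Bou14} J. Bourgain, An application of group expansion to the Anderson--Bernoulli model, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[BDG16]{BDG16} J. Bourgain, C. Demeter and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math.} 184 (2016).

\bibitem[CKM87]{CKM87} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987).

\bibitem[CCGSYZ26]{CCGSYZ26} A. Chang, M. Chen, S. Guo, M. Shen, T. Yang and J. Zahl, On planar Nikodym-type sets, arXiv:2609.39217.

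\bibitem[CGY23]{CGY23} M. Chen, S. Guo and T. Yang, A multi-parameter cinematic curvature, arXiv:2306.01606.

\bibitem[Fal97]{Fal97} K. Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem[FH09]{FH09} D.-J. Feng and H. Hu, Dimension theory of iterated function systems, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem[GGW24]{GGW24} S. Gan, S. Guo and H. Wang, A restricted projection problem for fractal sets in $\R^n$, \emph{Camb. J. Math.} 12 (2024).

\bibitem[Har24]{Har24} T. L. J. Harris, Length of sets under restricted families of projections onto lines, \emph{Contemp. Math.} 792 (2024).

\bibitem[Hoc14]{Hoc14} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).

\bibitem[HS17]{HS17} M. Hochman and B. Solomyak, On the dimension of Furstenberg measure for $SL_2(\R)$ random matrix products, \emph{Invent. Math.} 210 (2017).

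\bibitem[JO26]{JO26} S. Jeon and C. Oh, Positive measure for restricted projections along smooth non-degenerate curves, arXiv:2608.21822.

\bibitem[Kit23]{Kit23} S. Kittle, Absolutely continuous Furstenberg measures, preprint, 2023.

\bibitem[Mar54]{Mar54} J. M. Marstrand, Some fundamental geometrical properties of plane sets of fractional dimensions, \emph{Proc. London Math. Soc.} 4 (1954).

\bibitem[MM87]{MM87} F. Martinelli and L. Micheli, On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy, \emph{J. Stat. Phys.} 48 (1987).

\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[PS00]{PS00} Y. Peres and W. Schlag, Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions, \emph{Duke Math. J.} 102 (2000).

\bibitem[PS95]{PS95} M. Pollicott and K. Simon, The Hausdorff dimension of $\lambda$-expansions with deleted digits, \emph{Trans. Amer. Math. Soc.} 347 (1995).

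\bibitem[Rap24]{Rap24} A. Rapaport, Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\R$, preprint, 2024.

\bibitem[Ren24]{Ren24} H. Ren, A dichotomy for the dimension of SRB measure, \emph{Adv. Math.} (2024).

\bibitem[RS21]{RS21} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021).

\bibitem[SSS18]{SSS18} S. Saglietti, P. Shmerkin and B. Solomyak, Absolute continuity of non-homogeneous self-similar measures, \emph{Adv. Math.} 335 (2018).

\bibitem[She18]{She18} W. Shen, Hausdorff dimension of the graphs of the classical Weierstrass functions, \emph{Math. Z.} 289 (2018).

\bibitem[Shm14]{Shm14} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[SS16]{SS16} P. Shmerkin and B. Solomyak, Absolute continuity of self-similar measures, their projections and convolutions, \emph{Trans. Amer. Math. Soc.} 368 (2016).

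\bibitem[SSU01]{SSU01} K. Simon, B. Solomyak and M. Urba\'nski, Invariant measures for parabolic IFS with overlaps and random continued fractions, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem[Sol95]{Sol95} B. Solomyak, On the random series $\sum\pm\lambda^n$ (an Erd\H os problem), \emph{Ann. of Math.} 142 (1995).

\bibitem[Tsu01]{Tsu01} M. Tsujii, Fat solenoidal attractors, \emph{Nonlinearity} 14 (2001).

\bibitem[Zah26]{Zah26} J. Zahl, On maximal functions associated to families of curves in the plane, \emph{Duke Math. J.} 175 (2026).

\end{thebibliography}

\end{document}
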